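\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\ints}{\int^{*}}
\newcommand{\step}[1]{\medskip\noindent\underline{\em #1}\par\nopagebreak\smallskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}

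\title{Harmonic analysis of SLE curves and CLE gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Fourier dimension of two basic families of conformally invariant fractals. Almost surely, every arc of $\SLE_\kappa$, $0<\kappa<8$, and the gasket of $\CLE_\kappa$, $4<\kappa<8$, is a Salem set: its Fourier and Hausdorff dimensions agree. This covers the scaling limits of critical percolation clusters and interfaces, and it implies that the frontier of planar Brownian motion is a Salem set. The measures we use are multiplicative chaoses driven by the Loewner flow. We also show that the natural parametrization of $\SLE_\kappa$ has polynomial Fourier decay for all $\kappa<8$, with the optimal exponent when $\kappa\le 16/3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and state of the art.}

Let $\nu$ be a finite measure carried by a set $E\subset\R^2$, and let $\widehat\nu(\xi)=\int e^{i\xi\cdot z}\nu(dz)$. The \emph{Fourier dimension} $\dim_F\nu$ is the supremum of the $s\in[0,2]$ such that $\widehat\nu(\xi)=O(|\xi|^{-s/2})$. The Fourier dimension of $E$ is the supremum of $\dim_F\nu$ over the probability measures carried by $E$. One always has $\dim_FE\le\dim_HE$ (see \cite{Mat}), and $E$ is a \emph{Salem set} when equality holds. The gap can be as large as possible: a segment has Fourier dimension $0$, whereas a circle is a Salem set. Randomness alone does not settle the matter either. Brownian images of compact sets are Salem sets \cite{Kah}, but the graph of Brownian motion is not \cite{FOS}. The purpose of this article is to prove the Salem property for the fractals that arise as scaling limits of critical planar models.

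Garban and Vargas \cite{GV} began the Fourier analysis of one canonical object of random conformal geometry, Gaussian multiplicative chaos (GMC). They showed that its Fourier coefficients on the circle tend to zero, and they asked for the rate. The Fourier dimension of GMC has since been computed \cite{LQT,OV}, as has that of Mandelbrot cascades \cite{CHQW,CLS}, and the critical case is now understood in detail \cite{AH,CCFG1,CCFG2,Wong}. These measures are products of independent layers, and at small scales distant regions are conditionally independent. Both features are used heavily in those works.

The other canonical objects are the Schramm--Loewner evolution \cite{Sch} and the conformal loop ensemble \cite{She}. Let $0<\kappa<8$, put $a=2/\kappa$, and let $B$ be a standard Brownian motion. Chordal $\SLE_\kappa$ in the upper half-plane $\HH$ is the curve $\eta$ generating the Loewner chain
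\begin{equation}\label{loewner}
\partial_tg_t(z)=\frac{a}{g_t(z)+B_t},\qquad g_0(z)=z .
\end{equation}
It is continuous and transient \cite{RS}, and its Hausdorff dimension is \cite{RS,Bef}
\[
d_\kappa=1+\frac\kappa8 .
\]
It carries a canonical measure $\mu$, the \emph{natural parametrization} \cite{LS,LZ}, which is a multiple of its $d_\kappa$-dimensional Minkowski content \cite{LR}.

For $4<\kappa<8$, $\CLE_\kappa$ is a random collection of loops in the unit disc $\D$ that locally look like $\SLE_\kappa$. Its \emph{gasket} is the closure of the union of the outermost loops. It has Hausdorff dimension \cite{SSW,MSW}
\[
D_\kappa=2-\frac{(8-\kappa)(3\kappa-8)}{32\kappa}.
\]
For $\kappa=6$ the curve and the gasket describe the interfaces and the clusters of critical site percolation on the triangular lattice \cite{Smi,CN}.

Here there are no independent layers. A single Brownian motion drives the whole curve, and each of its increments acts on the entire remaining domain. The conditional mean of $\mu$ given an initial arc is singular all along that arc, and new randomness keeps modifying this rough part. We are not aware of any earlier result on the Fourier dimension of these sets.

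\subsection{The main results and perspectives}

\subsubsection{Main results.}

The first result concerns the curve.

\begin{theorem}\label{thmSLE}
Let $0<\kappa<8$. Almost surely, for all $0\le t_1<t_2$, the arc $\eta[t_1,t_2]$ is a Salem set of dimension $d_\kappa$. On the same event, so is its image under every $C^\infty$ diffeomorphism defined on a neighbourhood of the arc.
\end{theorem}

The second concerns the gasket.

\begin{theorem}\label{thmCLE}
Let $4<\kappa<8$. Almost surely, the gasket of $\CLE_\kappa$ is a Salem set of dimension $D_\kappa$. On the same event, so is its image under every $C^\infty$ diffeomorphism defined on a neighbourhood of it.
\end{theorem}

In particular, the scaling limits of the percolation interface and of the percolation cluster have Fourier dimensions $7/4$ and $91/48$. Since the diffeomorphism may depend on the set, the results pass to random domains and to other models. We give one example. The \emph{frontier} of a compact set is the boundary of the unbounded component of its complement.

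\begin{corollary}\label{corBM}
The frontier of a planar Brownian path $W[0,1]$ is almost surely a Salem set of dimension $4/3$.
\end{corollary}

The measures behind Theorem \ref{thmSLE} are perturbations of $\mu$. For $\mu$ itself, set
\[
s_\kappa=\min\Big\{1+\frac\kappa8,\ \frac{(8-\kappa)(32-\kappa)}{8\kappa}\Big\}.
\]
This exponent is positive for all $\kappa<8$, and it equals $d_\kappa$ exactly when $\kappa\le16/3$.

\begin{theorem}\label{thmNat}
Let $0<\kappa<8$. Almost surely, for every $\psi\in C_c^\infty(\HH)$ and every $s<s_\kappa$,
\[
\int e^{i\xi\cdot z}\psi(z)\,\mu(dz)=O(|\xi|^{-s/2}).
\]
If $\kappa\le16/3$, then $\dim_F(\psi\mu)=d_\kappa$ whenever $\psi\ge0$ and $\psi\mu\ne0$.
\end{theorem}

The sharp range contains the values $\kappa=2,3,4,16/3$, which correspond to loop-erased walk, the Ising model, the free field and the FK--Ising model.

\subsubsection{Perspectives and conjectures.}

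\begin{remark}
The proof of Theorem \ref{thmNat} allows $\xi\cdot z$ to be replaced by $\lambda\Phi(z)$, simultaneously for all smooth $\Phi$ without critical points on $\supp\psi$. For $\kappa\le6$ we have $s_\kappa>1$. Hence, almost surely, the image of $\psi\mu$ under \emph{every} such $\Phi$ has a density in $L^2(\R)$. In particular no direction of projection is exceptional.
\end{remark}

\begin{remark}
Only the upper bounds on the Hausdorff dimensions are used below. We therefore obtain new proofs of the lower bounds of \cite{Bef,MSW}, with no two-point estimate.
\end{remark}

\noindent{\bfseries Open problems.}
\begin{itemize}
\item For $16/3<\kappa<8$ we do not determine the Fourier dimension of $\psi\mu$. We expect it to be $d_\kappa$. Our bound ignores the oscillation of the conditional mean along the part of the curve already drawn.
\item Are the carpets of $\CLE_\kappa$, $8/3<\kappa\le4$, Salem sets? Their exploration involves principal values, and we do not treat it.
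\item Does $|\xi|^{d_\kappa/2}\widehat{\psi\mu}(\xi)$ converge in law to a mixed Gaussian, as happens for GMC with small parameter \cite{GV}?
\item Does the Fourier transform of harmonic measure on $\SLE_\kappa$ tend to zero?
\end{itemize}

\subsubsection{Relation to other models and results.}

Several ingredients come from earlier work.
\begin{itemize}
\item Our measures are limits of positive martingales in the sense of Kahane \cite{Kah87}. Treating coarse scales by integration by parts and fine scales by martingale inequalities is the scheme used for cascades and GMC \cite{CHQW,CLS,LQT,OV}. Combining concentration with a net, in order to handle many test functions at once, follows Shmerkin and Suomala \cite{SS}.
\item The angular diffusion and its principal eigenfunction are the usual tools for one-point estimates \cite{RS,Bef,SSW}. We penalize points that are approached in a degenerate way, which is in the spirit of the good points of \cite{Ber} and of the second moment arguments in \cite{MSW}.
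\end{itemize}
The main new step is Lemma \ref{lemBracket}. It replaces spatial independence by a deterministic area bound in the uniformizing coordinate, and so reduces the bracket of the Fourier transform to a one-point quantity.

\section{Proof of the Salem property}

We build a measure on the fractal as the limit of a positive martingale. Its Fourier transform is then a stochastic integral, and it suffices to bound the bracket. The scales coarser than the wavelength contribute almost nothing, because the integrand is smooth there. At finer scales we give up the oscillation and bound the bracket directly.

We will prove a form of decay that is invariant under changes of coordinates. For $N\ge2$ and $L\ge1$, let $\mathcal A_{N,L}$ be the set of pairs $(\Phi,\psi)$ of real functions on $\R^2$, with $C^N$ norms at most $L$, such that $|\nabla\Phi|\ge1/L$ on $\supp\psi$.

\begin{definition}
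A compactly supported finite measure $\nu$ has \emph{uniform decay of order $s$} if there is an $N$ such that, for every $L$,
\[
\sup_{\lambda\ge1}\ \sup_{(\Phi,\psi)\in\mathcal A_{N,L}}\lambda^{s/2}\Big|\int e^{i\lambda\Phi}\psi\,d\nu\Big|<\infty .
\]
A set is \emph{$s$-rich} if it contains the support of a nonzero positive measure with this property.
\end{definition}

Linear phases, multiplied by a cutoff, show that such a $\nu$ satisfies $\widehat\nu(\xi)=O(|\xi|^{-s/2})$. Let $F$ be a smooth diffeomorphism defined near $\supp\nu$. After multiplication by fixed cutoffs, $(\Phi\circ F,\psi\circ F)$ lies in some $\mathcal A_{N,L'}$, so $F_*\nu$ also has uniform decay of order $s$. In view of the known Hausdorff dimensions, it is thus enough to prove that the arcs are $s$-rich for all $s<d_\kappa$ and that the gasket is $s$-rich for all $s<D_\kappa$.

\subsection{The exploration.}

We treat the two models together. For the curve, $D_0=\HH$ and $\Gamma=\eta[0,\infty)$. For the gasket, $D_0=\D$ and $\Gamma$ is the gasket. Put
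\[
\beta=\frac8\kappa-1>0,\qquad \mathcal G=\frac12\partial_\theta^2+\frac{1-\beta}2\cot\theta\,\partial_\theta .
\]

\step{The curve.}
Let $D_t$ be the domain of $g_t$, let $\Upsilon(z)$ be its conformal radius seen from $z$, and set
\[
Z=g_t+B_t,\qquad \theta=\arg Z,\qquad \varrho=\frac{\Im Z}{|Z|^2}.
\]
By \eqref{loewner} and It\^o's formula, at a fixed point $z$,
\begin{equation}\label{sde}
d\log\Upsilon=-2a\varrho^2dt,\qquad d\theta=\frac{1-\beta}2\cot\theta\,\varrho^2dt-\varrho\,dB .
\end{equation}
This holds until $z$ is swallowed, or forever if it is not. At that terminal time $\theta$ tends to $0$ or $\pi$.

\step{The gasket.}
We recall the construction of \cite{She}; see also \cite{SSW} and \cite[Section 2]{MSW}. Towards each $z\in\D$ one runs a radial $\SLE_\kappa(\kappa-6)$ from $1$, with force point next to $1$. By target invariance \cite{SW}, these processes can be coupled so that any two agree, up to a time change, until their targets are separated, and are conditionally independent afterwards.

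The unexplored component containing $z$ has two marked boundary points, the tip and the force point. Let $\theta(z)$ be $\pi$ times the harmonic measure of the arc between them, the arc being chosen so that $\theta$ starts from $0$ and is continuous in time. When $\theta(z)$ reaches $\pi$, the point $z$ is surrounded by its outermost loop, and the boundary of its component lies in $\Gamma$. We stop exploring that component.

Let $z_1,z_2,\dots$ be dense in $\D$. The $j$-th \emph{branch} is the process aimed at $z_j$, from the time when $z_j$ is separated from $z_1,\dots,z_{j-1}$ until $\theta(z_j)=\pi$. It may be empty. We parametrize it by capacity seen from $z_j$, and it is driven by a new Brownian motion $B^j$. Let $\varrho$ be the Poisson kernel at the tip, normalized by $\varrho(z_j)=\sqrt\kappa/2$.

With a suitable sign for $B^j$, equations \eqref{sde} hold again, now with instantaneous reflection of $\theta$ at $0$. At $z=z_j$ this is the diffusion of \cite{SSW}, and at other points it is the coordinate change of \cite{SW}. Any initial part of the exploration towards a point $z$ uses only finitely many branches, since the component of $z$ still contains some $z_j$.

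\step{The common description.}
An \emph{instant} is a pair $(j,t)$, with $j=1$ for the curve. Instants are ordered lexicographically, and each $B^j$ is a Brownian motion in the resulting filtration. We write
\[
\ints\cdots dt=\sum_j\int_0^\infty\cdots dt,\qquad \ints\cdots dB=\sum_j\int_0^\infty\cdots dB^j_t .
\]
Only the following three facts will be used to construct the measures.
\begin{enumerate}
\item[(E1)] At each instant there is an adapted simply connected domain $D$, possibly empty, with conformal radius $\Upsilon$ and with harmonic functions $\theta\in[0,\pi)$ and $\varrho>0$. Either $\theta\equiv0$, or there is a conformal or anticonformal bijection $Z:D\to\HH$ such that $\theta=\arg Z$ and $\varrho=\sin\theta/|Z|$.
\item[(E2)] Call \emph{history} of $z$ the set of instants at which $z\in D$. The domains decrease along a history, and all points of the current domain have had the same history so far. For fixed $z$, \eqref{sde} holds along the history, which ends when $\theta$ reaches an absorbing endpoint. For the curve both endpoints are absorbing. For the gasket $\pi$ is absorbing and $0$ is reflecting.
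\item[(E3)] For fixed $z$, almost surely, $\dist(z,\Gamma\cup\partial D_0)\le\Upsilon(z)$ throughout the history of $z$.
\end{enumerate}
Along the history of $z$ we use the clock $\tau=\int\varrho(z)^2dt$, in which $\theta$ has generator $\mathcal G$. We also write
\[
\ell=\log(\Upsilon_0/\Upsilon)=2a\tau,
\]
where $\Upsilon_0$ is the conformal radius of $D_0$.

\subsection{A multiplicative chaos on $\Gamma$.}

For the curve, let $u=\sin\theta$ and $\alpha=2-d_\kappa$. For the gasket, let $u=\cos(\theta/2)$ and $\alpha=2-D_\kappa$. In both cases $0<\alpha<1$, and differentiation shows that $\varphi_0=u^\beta$ satisfies
\[
\mathcal G\varphi_0=-2a\alpha\,\varphi_0 .
\]
The eigenvalue $2a\alpha$ is $\beta/2$ for the curve and $\beta(2-\beta)/8$ for the gasket.

For $\eps\ge0$, define
\begin{equation}\label{defV}
\varphi=\varphi_0e^{-\eps/\varphi_0},\qquad
V=\frac{\mathcal G\varphi}{\varphi}+2a\alpha=-2a\alpha\frac{\eps}{\varphi_0}+\frac12\Big(\frac{\eps}{\varphi_0}\Big)^2\Big(\frac{\varphi_0'}{\varphi_0}\Big)^2 .
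\end{equation}
When $\eps>0$, the function $\varphi$ is smooth on $[0,\pi]$ and vanishes to infinite order at the absorbing endpoints. At the reflecting endpoint it is even and positive.

Let $\omega=\omega(\eps)=(2a)^{-1}\sup\max(-V,0)$. We claim that
\begin{equation}\label{omega}
\omega(\eps)\to0\quad\text{as }\eps\to0 .
\end{equation}
Where $\varphi_0\ge\sqrt\eps$, we have $V\ge-2a\alpha\sqrt\eps$. Elsewhere $\theta$ is close to an absorbing endpoint, so $|\varphi_0'/\varphi_0|\ge c/u\ge c\,\eps^{-1/(2\beta)}$. Minimizing \eqref{defV} over the value of $\eps/\varphi_0$ then gives $V\ge-C\eps^{1/\beta}$. This proves \eqref{omega}. From now on $\eps$ is small enough that $\alpha+\omega<1$.

Along the history of $z$, set
\[
M=\Upsilon^{-\alpha}\varphi(\theta)e^{-I},\qquad I=\int_0^\tau V(\theta)\,d\tau',
\]
and set $M=0$ once the history has ended. We denote the initial value by $M_0(z)$; it is a smooth positive function on $D_0$. By It\^o's formula,
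\[
dM=-M\frac{\varphi'}{\varphi}(\theta)\,\varrho\,dB .
\]

Fix a compact set $K\subset D_0$. Constants implicit in $\lesssim$ are deterministic. They may depend on $\kappa$, $\eps$, $K$ and the order of any derivative, but never on the instant or on the index $k$ below. Since $I\ge-\omega\ell$, we have on $K$
\begin{equation}\label{Mbound}
M\lesssim e^{(\alpha+\omega)\ell}\varphi(\theta).
\end{equation}
Hence, in the clock $\tau$, $M$ is a continuous martingale, bounded on bounded intervals.

Choose a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_0=\chi(\ell)$ and $\chi_k=\chi(\ell-k)-\chi(\ell-k+1)$ for $k\ge1$. Thus $\chi_k$ vanishes unless $|\ell-k|\le1$. At each instant define
\[
H_k(z)=-\chi_k\,\Upsilon^{-\alpha}e^{-I}\varphi'(\theta)\,\varrho\qquad(z\in D),
\]
and let $H_k=0$ outside $D$. Index $M$ by $\ell$. Integration by parts gives
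\begin{equation}\label{Mn}
M^{(n)}(z):=\int_n^{n+1}|\chi'(\ell-n)|\,M_\ell(z)\,d\ell=M_0(z)+\sum_{k=0}^n\ints H_k(z)\,dB .
\end{equation}
By \eqref{Mbound}, $\E\ints H_k(z)^2dt$ is bounded on $K$ for each $k$. The stochastic Fubini theorem therefore applies. For bounded $f$ supported in $K$ it yields
\begin{equation}\label{Delta}
\int fM^{(n)}dz=\int fM_0\,dz+\sum_{k=0}^n\Delta_k(f),\qquad \Delta_k(f)=\ints\Big(\int fH_k\,dz\Big)dB .
\end{equation}
Write $\langle\Delta_k(f)\rangle=\ints|\int fH_k\,dz|^2dt$ for the bracket. It is at most $\|f\|_\infty^2Q_k$, where
\[
Q_k=\ints\Big(\int_K|H_k|\,dz\Big)^2dt .
\]

\begin{proposition}\label{propMain}
Let $0<\gamma\le2$. Suppose that the following hold for every compact $K\subset D_0$.
\begin{enumerate}
\item[(A)] $\E Q_k\lesssim e^{-\gamma k}$.
\item[(B)] The functions $H_k$ are smooth on $D_0$. There are random functions $P_k\ge0$ such that, on $K$ and for every multi-index $m$,
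\[
|\partial^mH_k|\lesssim e^{(|m|+1)k}P_k,\qquad\text{and}\qquad \E\ints\!\!\int_KP_k^2\,dz\,dt\lesssim k+1 .
\]
\end{enumerate}
Then $M^{(n)}dz$ converges vaguely, almost surely, to a measure $\nu$ carried by $\Gamma\cap D_0$, with $\E\nu(dz)=M_0\,dz$. Almost surely, $\psi_0\nu$ has uniform decay of order $s$ for all $s<\gamma$ and all $\psi_0\in C_c^\infty(D_0)$.
\end{proposition}

\begin{proof}
By (A), $\sum_k\|\Delta_k(f)\|_{L^2}<\infty$. So \eqref{Delta} converges almost surely and in $L^2$. The densities $M^{(n)}$ are nonnegative, so a countable family of test functions gives the limit $\nu$. For each fixed continuous $f$ supported in $K$, almost surely,
\[
\nu(f)=\int fM_0\,dz+X(f),\qquad X(f)=\sum_k\Delta_k(f),
\]
and $\E X(f)=0$. By (E3), $M^{(n)}(z)>0$ forces $\dist(z,\Gamma\cup\partial D_0)\le\Upsilon_0(z)e^{-n}$. Hence $\nu$ is carried by $\Gamma$.

Smooth factors can be absorbed into $\psi$, so it suffices to consider one cutoff $\psi_0$ at a time, from a countable family. Take $K\supset\supp\psi_0$. Fix $0<\delta<\gamma/5$, an integer $N>4/\delta$, and $L\ge1$. Constants may now depend on these choices. The random variable
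\[
\Xi=\sum_k\Big(e^{(\gamma-\delta)k}Q_k+e^{-k}\ints\!\!\int_KP_k^2\,dz\,dt\Big)
\]
has finite mean. Let $f=e^{i\lambda\Phi}\psi\psi_0$, with $\lambda\ge1$ and $(\Phi,\psi)\in\mathcal A_{N,L}$.

If $e^k\le\lambda^{1-\delta}$, we integrate by parts $N-1$ times along $\nabla\Phi/|\nabla\Phi|^2$. By (B),
\[
\Big|\int fH_k\,dz\Big|\lesssim\lambda^{1-N}e^{Nk}\int_KP_k\,dz,
\qquad\text{so}\qquad
\langle\Delta_k(f)\rangle\lesssim\Xi\lambda^{3-2N\delta}\le\Xi\lambda^{-5}.
\]
For the remaining $k$ we use $\langle\Delta_k(f)\rangle\lesssim\Xi e^{-(\gamma-\delta)k}$. Summing the square roots, and noting that $(1-\delta)(\gamma-\delta)\ge\gamma-3\delta$, we obtain
\begin{equation}\label{bracket}
\langle X(f)\rangle\lesssim\Xi\,\lambda^{-(\gamma-3\delta)} .
\end{equation}
The random factor $\Xi$ is the same for all $\lambda$, $\Phi$ and $\psi$.

If $Y$ is the real or imaginary part of $X(f)$ and $v\in\R$, then $\E\exp(vY-v^2\langle Y\rangle/2)\le1$. For the gasket this follows by conditioning on the branches in turn and applying Fatou's lemma. Consequently, for any $\Lambda\ge1$,
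\begin{equation}\label{bernstein}
\PP\Big(|X(f)|>\Lambda^{-(\gamma-5\delta)/2},\ \langle X(f)\rangle\le\Lambda^{-(\gamma-4\delta)}\Big)\le4e^{-\Lambda^\delta/4}.
\end{equation}

A ball of $C^N$ on a square can be covered by $\exp(Ch^{-2/N})$ balls of radius $h$ in the uniform norm \cite{KT}. We apply this with $h$ of order $\Lambda^{-2}$. The family of all the above functions $f$ with $\lambda\in[\Lambda,2\Lambda]$ thus contains a $\Lambda^{-1}$-net for the uniform norm with at most $\exp(C\Lambda^{4/N})$ elements. Since $4/N<\delta$, we can sum \eqref{bernstein} over this net and over $\Lambda\in\{1,2,4,\dots\}$.

By \eqref{bracket} and the Borel--Cantelli lemma, almost surely, for all large dyadic $\Lambda$, every $f$ in the net satisfies $|X(f)|\le\Lambda^{-(\gamma-5\delta)/2}$. Passing from the net to an arbitrary $f$ changes $\nu(f)$ by at most $\Lambda^{-1}\nu(K)$. One integration by parts gives $\int fM_0\,dz=O(\Lambda^{-1})$. Hence $\psi_0\nu$ has uniform decay of order $\gamma-5\delta$. We conclude by letting $\delta\to0$ along a sequence.
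\end{proof}

\subsection{The two estimates.}\label{secEst}

We now check (A) and (B) for $\eps>0$. The two lemmas are stated so that they also apply to the curve with $\eps=0$.

\step{The bracket estimate.}
Partition $(0,\pi)$ into intervals $J$ on which $\sigma_J/2<\sin\theta\le\sigma_J$, where $\sigma_J\in\{1,\frac12,\frac14,\dots\}$ and each value is used at most twice. For a given $k$, put
\[
F_J=1_K\,1_{\{\theta\in J\}}\,\chi_k\,M\,\Big|\frac{\varphi'}{\varphi}(\theta)\Big|\sin\theta .
\]

\begin{lemma}\label{lemBracket}
Let $m_J$ be a deterministic upper bound for $F_J$, and let
\[
T_J=\sup_{z\in K}\E\int\frac{F_J(z)}{\sin^2\theta}\,d\tau ,
\]
the integral being taken along the history of $z$. Then
\[
(\E Q_k)^{1/2}\lesssim\sum_J\Big(m_JT_J\min\{e^{-2k}/\sigma_J,\,1\}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
An instant with $\theta\equiv0$ occurs only for the gasket, and then $H_k=0$ because $\varphi'(0)=0$. At any other instant, (E1) gives $1_K|H_k|=\sum_JF_J/|Z|$.

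Since $\Upsilon=2\Im Z/|Z'|$, the area element in the coordinate $Z=re^{i\theta}$ is
\[
dz=\frac{\Upsilon^2}{4}\,\frac{dr}{r}\,\frac{d\theta}{\sin^2\theta}.
\]
Where $F_J\neq0$ we have $\Upsilon\lesssim e^{-k}$. So for every $R>0$,
\[
\big|\{F_J\ne0,\ R\le|Z|<2R\}\big|\lesssim A_J:=\min\{e^{-2k}/\sigma_J,\,1\},
\]
where the second bound holds because $K$ has finite area. Summing over the annuli of radii $R,2R,4R,\dots$ gives
\[
\int_{\{|Z|\ge R\}}\frac{F_J}{|Z|}\,dz\lesssim\frac{m_JA_J}{R}.
\]
Now expand the square below, and order the two points according to the value of $|Z|$:
\begin{align*}
\Big(\int\frac{F_J}{|Z|}\,dz\Big)^2
&\le2\int\frac{F_J(z)}{|Z(z)|}\int_{\{|Z(z')|\ge|Z(z)|\}}\frac{F_J(z')}{|Z(z')|}\,dz'\,dz\\
&\lesssim m_JA_J\int\frac{F_J}{|Z|^2}\,dz
=m_JA_J\int\frac{F_J}{\sin^2\theta}\,\varrho^2\,dz .
\end{align*}
Integrate over all instants and take expectations. Since $\varrho^2dt=d\tau$ along each history, the result is $\lesssim m_JA_JT_J$. Minkowski's inequality in $J$ finishes the proof.
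\end{proof}

Let $\eps>0$. We have $\E M_\tau(z)=M_0(z)$, and $\chi_k$ is supported on a $\tau$-interval of length at most $1/a$. Together with \eqref{Mbound}, this allows us to take
\[
m_J\lesssim e^{(\alpha+\omega)k}\,\sigma_J\sup_J|\varphi'|,\qquad T_J\lesssim\sigma_J^{-1}\sup_J|\varphi'/\varphi| .
\]
Near the reflecting endpoint, both suprema are $O(\sigma_J)$. Near an absorbing endpoint, the second is $O(\sigma_J^{-\beta-1})$, while the first is smaller than any power of $\sigma_J$. In all cases
\[
m_JT_J\,e^{-2k}/\sigma_J\lesssim e^{-(2-\alpha-\omega)k}\,\sigma_J .
\]
As $\sum_J\sigma_J^{1/2}<\infty$, condition (A) holds with
\begin{equation}\label{gamma}
\gamma=2-\alpha-\omega(\eps).
\end{equation}

\step{The smoothness estimate.}

\begin{lemma}\label{lemSmooth}
The functions $H_k$ are smooth on $D_0$, and $|\partial^mH_k|\lesssim e^{(|m|+1)k}P_k$ on $K$, where
\[
P_k=1_{\{|\ell-k|\le1\}}\,\varrho\quad\text{if }\eps>0,
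\qquad
P_k=1_{\{|\ell-k|\le1\}}\,\varrho\,\sin^{\beta-1}\theta\quad\text{for the curve with }\eps=0 .
\]
\end{lemma}

\begin{proof}
By Koebe's theorems, $\Upsilon$ is comparable to the distance to $\partial D$, and $|\partial^m\log\Upsilon|\lesssim\Upsilon^{-|m|}$ for $m\neq0$. In particular $\chi_k$ vanishes near $\partial D\cap D_0$, so extending $H_k$ by zero preserves smoothness.

A nonnegative harmonic function $h$ on $D$ satisfies $|\partial^mh|\lesssim h\Upsilon^{-|m|}$. Applying this to $\varrho$, $\theta$ and $\pi-\theta$, we get for $m\neq0$
\begin{equation}\label{harnack}
|\partial^m\varrho|\lesssim\varrho\,\Upsilon^{-|m|},\qquad|\partial^m\theta|\lesssim\sin\theta\,\Upsilon^{-|m|}.
\end{equation}
Hence the derivatives of order $m$ of $\varphi'(\theta)$ are $O(\Upsilon^{-|m|})$ if $\eps>0$. For the curve with $\eps=0$ they are $O(\Upsilon^{-|m|}\sin^{\beta-1}\theta)$. In the latter case $I=0$, and Leibniz's rule concludes.

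It remains to differentiate $e^{-I}$ when $\eps>0$. From \eqref{defV},
\[
|V^{(i)}|\lesssim u^{-2\beta-2}\sin^{-i}\theta,\qquad u^{-2\beta-2}\lesssim1+V+2a\omega .
\]
By (E2), $I(z)$ is the integral of $V(\theta(z))\varrho(z)^2dt$ over a set of instants that does not depend on $z\in D$. At each of these instants \eqref{harnack} holds, with a conformal radius at least as large as the current one. Writing $y=I+\omega\ell\ge0$, we obtain for $m\ne0$
\[
|\partial^mI|\lesssim\Upsilon^{-|m|}\int_0^\tau u^{-2\beta-2}d\tau'\lesssim\Upsilon^{-|m|}(y+\ell).
\]
Therefore
\[
|\partial^me^{-I}|\lesssim\Upsilon^{-|m|}e^{\omega\ell}e^{-y}(1+y+\ell)^{|m|}\lesssim\Upsilon^{-|m|}e^{\omega\ell}(1+\ell)^{|m|}.
\]
Leibniz's rule now gives $|\partial^mH_k|\lesssim e^{(|m|+\alpha+\omega)k}(1+k)^{|m|}P_k$. This is enough, since $\alpha+\omega<1$.
\end{proof}

For $\eps>0$ and each $z$, the integral $\ints P_k(z)^2dt$ is the $\tau$-time spent in $\{|\ell-k|\le1\}$, which is at most $1/a$. So (B) holds.

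\subsection{End of the proof of Theorems \ref{thmSLE} and \ref{thmCLE}.}

Fix $s<2-\alpha$. By \eqref{omega} and \eqref{gamma}, we can apply Proposition \ref{propMain} with some $\eps>0$ and $\gamma>s$. Since $\E\nu\ne0$, the set $\Gamma\cap D_0$ is $s$-rich with positive probability. It remains to prove zero--one laws. The events involved are projections of Borel sets, so they are measurable for the completed $\sigma$-fields.

\step{The curve.}
Let $E_t$ be the event that $\eta[0,t]\cap\HH$ is $s$-rich. These events increase with $t$. By scaling, they all have the same probability. By transience, a compact subset of $\Gamma$ lies in some $\eta[0,t]$, so this probability is positive. Blumenthal's law, applied to $\bigcap_{t>0}E_t$, shows that it equals $1$.

Now let $t_1<t_2$ be rational. By the Markov property, $\eta[t_1,t_2]$ contains the image of $\widetilde\eta[0,t_2-t_1]\cap\HH$ under a conformal map defined on $\HH$, where $\widetilde\eta$ is an $\SLE_\kappa$. So $\eta[t_1,t_2]$ is almost surely $s$-rich. Every arc contains one with rational endpoints. Letting $s\uparrow d_\kappa$ along a sequence proves Theorem \ref{thmSLE}.

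\step{The gasket.}
Let $p>0$ be the probability that $\Gamma\cap\D$ is $s$-rich. Consider the first branch from a time at which the tip and the force point are distinct. Until $z_1$ is separated from the force point, the branch evolves, up to a time change, as a chordal $\SLE_\kappa$ aimed at the force point \cite{SW}.

Since $\kappa>4$, a chordal $\SLE_\kappa$ swallows a given point with $\theta\to0$ with positive probability. By scaling and Blumenthal's law, it swallows some point in this way before every positive time. Hence the first branch cuts off infinitely many components on which $\theta=0$.

Given the branch, the exploration starts afresh in each of these components. They therefore contain independent copies of $\CLE_\kappa$, whose gaskets are subsets of $\Gamma$ \cite{She}. By conformal invariance each of these gaskets is $s$-rich with probability at least $p$, so almost surely one of them is. Letting $s\uparrow D_\kappa$ proves Theorem \ref{thmCLE}. \qed

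\section{Proof of Theorem \ref{thmNat} via the Green function}

We now consider the curve with $\eps=0$. Then $M=\Upsilon^{-\alpha}\sin^\beta\theta$ is the $\SLE$ Green function of $D_t$. The function $\varphi$ no longer vanishes to infinite order at the endpoints, so we need to know how long $\theta$ stays near them.

\begin{lemma}\label{lemLyap}
Let $0<r<\beta$. Uniformly in $z\in K$ and $T\ge0$, with the integral stopped at the end of the history,
\[
\E\int_0^T\Upsilon^{-\alpha}\sin^{r-2}\theta\,d\tau\lesssim1+T .
\]
\end{lemma}

\begin{proof}
Since $2a\alpha=\beta/2$, we have
\begin{align*}
(\mathcal G+2a\alpha)\sin^r\theta&=-\frac{r(\beta-r)}2\sin^{r-2}\theta+\frac{(1+r)(\beta-r)}2\sin^r\theta\\
&\le-c\sin^{r-2}\theta+C\sin^\beta\theta
\end{align*}
for some $c,C>0$. The nonnegative process $\Upsilon^{-\alpha}\sin^r\theta$ thus has drift at most $-c\,\Upsilon^{-\alpha}\sin^{r-2}\theta+CM$ in the clock $\tau$. Stop it when $\sin\theta$ becomes small, take expectations using $\E M_\tau=M_0$, and remove the stopping by monotone convergence.
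\end{proof}

\step{The decay.}
Take $0<q\le1$ with $q<2\beta$, and then $0<r<\min\{\beta,2\beta-q\}$. Here $|\varphi'/\varphi|\sin\theta\le\beta$. So in Lemma \ref{lemBracket} we may take $m_J\lesssim e^{\alpha k}\sigma_J^\beta$, and Lemma \ref{lemLyap} gives $T_J\lesssim(k+1)\sigma_J^{\beta-r}$. Using $\min\{x,1\}\le x^q$, we get
\[
(\E Q_k)^{1/2}\lesssim\sum_J\Big((k+1)\,e^{-(2q-\alpha)k}\,\sigma_J^{2\beta-r-q}\Big)^{1/2}\lesssim\Big((k+1)\,e^{-(2q-\alpha)k}\Big)^{1/2}.
\]
Hence (A) holds for every positive $\gamma<\min\{2,4\beta\}-\alpha=s_\kappa$.

On $K$ we have $\sin^{2\beta-2}\theta\lesssim\Upsilon^{-\alpha}\sin^{r-2}\theta$. So (B) follows from Lemmas \ref{lemSmooth} and \ref{lemLyap}. Proposition \ref{propMain} now provides a measure $\nu$ such that every $\psi\nu$ has uniform decay of every order $s<s_\kappa$.

\step{The identification of the limit.}
Let $(\mathcal F_t)$ be the Brownian filtration, and let $\mu_t$ be the restriction of $\mu$ to $\eta[0,t]$. We use the defining property of the natural parametrization \cite{LS,LZ,LR}: the process $\mu_t$ is adapted and, with the appropriate normalization,
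\begin{equation}\label{natural}
\E[\mu(f)\mid\mathcal F_t]=\mu_t(f)+\int_{D_t}fM_t\,dz\qquad(f\in C_c(\HH)).
\end{equation}
Let $f\ge0$. Stopping \eqref{Mn} at time $t$ and integrating by parts gives
\[
\E\Big[\int fM^{(n)}dz\ \Big|\ \mathcal F_t\Big]=A^n_t+\int_{D_t}f\,\chi(\ell_t-n)M_t\,dz ,
\]
where
\[
A_t^n=\int f(z)\int_0^tM_v(z)\,d_v\big(-\chi(\ell_v(z)-n)\big)\,dz
\]
is nondecreasing in $t$.

Let $n\to\infty$. The left side converges in $L^2$ to $\E[\nu(f)\mid\mathcal F_t]$. The last term increases to the integral in \eqref{natural}. So $A^n_t$ converges in probability to some $A_t$, which is nondecreasing along rational times, and
\[
\E[\nu(f)-\mu(f)\mid\mathcal F_t]=A_t-\mu_t(f).
\]
The left side is a martingale in a Brownian filtration, so it is continuous. The right side shows that it has locally finite variation. It is therefore constant, equal to $\E[\nu(f)-\mu(f)]=0$. Thus $\nu=\mu$ almost surely.

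Finally, if $\psi\ge0$ and $\psi\mu\ne0$, then $\dim_F(\psi\mu)\le\dim_H\Gamma=d_\kappa$. This gives the last assertion of the theorem. \qed

\section{The Brownian frontier (Corollary \ref{corBM})}

The frontier has Hausdorff dimension $4/3$ \cite{LSW01}. We show that it is $s$-rich for every $s<4/3$.

Let $T$ be the time at which $\Im W$ attains its minimum on $[0,1]$. Given $T$, the two paths $W_{T\pm t}-W_T$ are independent. Their real parts are Brownian motions, and their imaginary parts are independent Brownian meanders \cite{Den}. The law of a meander is absolutely continuous with respect to that of a three-dimensional Bessel process \cite{Imh}. It thus suffices to consider the frontier of
\[
X=e^1[0,t_1]\cup e^2[0,t_2],
\]
where $t_1,t_2>0$ are fixed and $e^1,e^2$ are independent Brownian excursions in $\HH$ from $0$ to $\infty$.

The union of the two full excursions satisfies conformal restriction with exponent $2$. Hence its right boundary $\zeta$ is an $\SLE_{8/3}(2)$ curve \cite[Sections 4 and 8]{LSW03}. The set $e^1[t_1,\infty)\cup e^2[t_2,\infty)$ is closed and does not contain $0$, so an initial arc of $\zeta$ lies in $X$. The region to the right of $\zeta$ avoids $X$ and is joined to the lower half-plane across $(0,\infty)$. This initial arc therefore belongs to the frontier of $X$.

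At each positive rational time, the driving point of $\zeta$ is almost surely distinct from its force point. By Girsanov's theorem, the subsequent evolution is absolutely continuous with respect to that of $\SLE_{8/3}$ up to a positive stopping time. So every arc of $\zeta$ contains the conformal image of a set of the form $\widetilde\eta[0,t]\cap\HH$, $t>0$, to which the proof of Theorem \ref{thmSLE} applies. Every arc of $\zeta$ is thus $s$-rich for all $s<d_{8/3}=4/3$. \qed

\end{document}
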